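\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{question}{Question}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\Fl}{Fl}
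\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[K\"ahler deformations of moduli spaces of bundles]
{Rigidity under K\"ahler deformation of the moduli spaces of stable
bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Narasimhan and Ramanan proved that a small deformation of the moduli space
of stable bundles on a curve, with coprime rank and degree and fixed
determinant, is again such a moduli space. We prove the same for arbitrary
deformations through K\"ahler manifolds, in every rank and every genus
$g\ge 3$.
\end{abstract}
\maketitle

\section{Introduction}
Fix integers $g\ge2$, $r\ge2$ and $d$, with $r$ and $d$ coprime. For a
smooth projective complex curve $C$ of genus $g$, let $M_C$ be the moduli
space of stable vector bundles on $C$ of rank $r$ with a fixed determinant
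of degree $d$. Up to isomorphism it does not depend on that determinant. It
is a Fano manifold of dimension $n=(r^2-1)(g-1)$, and by
Ramanan~\cite{Ra}
\begin{equation}\label{pic}
H^2(M_C,\Z)=\Z\,\Theta,\qquad c_1(M_C)=2\Theta .
\end{equation}
The small deformations of $M_C$ have been understood for fifty years.

\begin{thm}{\rm \cite{NR1,Ty}}\label{local}
If $\{C_b\}$ is the Kuranishi family of $C$, then $\{M_{C_b}\}$ is a
complete family of deformations of $M_C$. Moreover, $M_C\cong M_{C'}$ only
if $C\cong C'$.
\end{thm}

Thus being a moduli space is an open condition in a smooth family. Local
deformation theory says nothing about whether it is closed, since the
complex structure may jump in the limit. The product
$\PP^1\times\PP^1$ specializes to a Hirzebruch surface, and the
projectivization of a stable bundle can specialize to that of an unstable
one. For rational homogeneous spaces with $b_2=1$, Hwang and
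Mok~\cite{HM1,HM2} proved that no jump occurs among K\"ahler manifolds. There
is one exception, found by Pasquier and Perrin~\cite{PP}, so such rigidity
is not a formal consequence of $b_2=1$. For the manifolds $M_C$ the
corresponding problem is the following.

\begin{question}\label{q}
{\it Is every manifold obtained from $M_C$ by deformation through compact
K\"ahler manifolds isomorphic to $M_{C'}$ for some smooth curve $C'$?}
\end{question}

\begin{rem}
(1) The answer is yes for $g=r=2$. The manifolds $M_C$ are then the smooth
intersections of two quadrics in $\PP^5$~\cite{Ne}, and these are all the
Fano threefolds of index $2$ and degree $4$~\cite{Is}. We know of no other
case in which the question has been answered.

(2) There are two things to exclude. The curves may tend to a singular
curve while the moduli spaces have a smooth limit. Or the curves may tend to
a smooth curve $C_0$ while the moduli spaces have a second limit besides
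$M_{C_0}$. Monodromy on cohomology does not rule out even the first
possibility. Indeed, $H^*(M_C,{\mathbb Q})$ is generated by K\"unneth
components of the Chern classes of a universal bundle~\cite{AB}, so the
monodromy is trivial when the curve acquires a separating node.
\end{rem}

Our approach resembles the argument by which Apostolov and
T{\o}nnesen-Friedman~\cite{AT}, building on Fujiki~\cite{Fu}, classified the
ruled surfaces with a K\"ahler metric of constant scalar curvature. They
start with such a metric on a special member of a family and deform it to
the nearby members. These can be taken stable, by the approximation theorem
of Narasimhan--Ramanan. There a uniqueness theorem identifies the deformed
metric with the standard one, and this constrains the special member.

We work with rational curves of minimal degree in place of
metrics. Such a curve on the special fibre deforms to the nearby fibres,
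where the standard objects are the Hecke curves. Those through a point $E$
are parametrized by a bundle of flags in $E$, which for $r=2$ is the ruled
surface $\PP(E)$. The heart of the matter is that these ruled manifolds
cannot jump to unstable ones, and the same approximation theorem supplies
the last step.

\begin{thm}\label{main}
Assume that $g\ge3$, or that $g=2$ and $d\not\equiv\pm1 \pmod r$. Let
$\cX\to B$ be a proper holomorphic submersion onto a connected complex
manifold, all of whose fibres are K\"ahler. If one fibre is isomorphic to
$M_C$, then every fibre is isomorphic to $M_{C'}$ for some smooth curve $C'$
of genus $g$.
\end{thm}

The idea of following the minimal rational curves through a general point of
the special fibre is due to Hwang and Mok~\cite{HM1}. Hecke curves were
introduced by Narasimhan and Ramanan~\cite{NR2}. They were used to recover
$C$ from $M_C$ by Hwang~\cite{Hw} and Hwang--Ramanan~\cite{HR}, and
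Sun~\cite{Su} proved their minimality and uniqueness. The two new steps are
Lemmas~\ref{commute} and~\ref{honest} below. The first shows that Hecke
modifications at distinct points still commute in the limit. The second
exploits the fact that a Hecke curve meets every divisor with degree
divisible by $r$.

\vspace{0.2cm}
As a consequence, the limit of a family of moduli spaces is determined by
the limit of the curves.

\begin{cor}\label{limit}
Let $g,r,d$ be as in Theorem~\ref{main}, and let $\{X_t\}$ be a smooth
proper family over a disc, with $X_t\cong M_{C_t}$ for $t\ne0$ and $X_0$
K\"ahler. Then $C_t$ converges in the moduli space of smooth curves to a
curve $C_0$, and $X_0\cong M_{C_0}$. In particular, if $X_t\cong M_C$ for
all $t\neq0$, then $X_0\cong M_C$.
\end{cor}

\section{Proof of Theorem~\ref{main}}

\subsection{Reduction to a one-parameter family}
Every fibre has $b_2=1$ and $c_1\ne0$. Being K\"ahler, it has either ample
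or anti-ample canonical bundle. Both conditions are open, so all fibres are
Fano. Locally over $B$, the family is therefore pulled back from the open
part $\mathsf H$ of a Hilbert scheme which parametrizes smooth subvarieties.
It suffices to show that the set $\mathsf H'\subset\mathsf H$ of
subvarieties isomorphic to some $M_C$ is open and closed.

It is open by Theorem~\ref{local}. Choose a family of pointed curves, over a
base of finite type, in which every curve of genus $g$ occurs. Then
$\mathsf H'$ is the image of the scheme of isomorphisms between the
associated moduli spaces and the members of $\mathsf H$. This scheme is of
finite type, because isomorphisms preserve the anticanonical polarization.
Hence each point of the closure of $\mathsf H'$ is a limit along an
algebraic curve which lifts to it. After stable reduction we are in the
following situation.

\smallskip
{\it $T$ is a smooth algebraic curve, $0\in T$, and $T^*=T\setminus\{0\}$.
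The morphism $\cX\to T$ is smooth and projective with Fano fibres, and
$\cC\to T$ is a stable curve of genus $g$, which over $T^*$ is smooth and
has a section. Over $T^*$, the family $\cX$ is the relative moduli space of
bundles with determinant a line bundle $\xi$ of relative degree $d$.}
\smallskip

We have to prove that $C_0$ is smooth and that $X_0\cong M_{C_0}$. A star
denotes restriction to $T^*$, and a subscript $0$ denotes the central fibre.
We replace $T$ by an \'etale neighbourhood of $0$ whenever convenient, and
assume that $0$ is the divisor of a function $t$. We fix a universal bundle
$\cU$ on $(\cC\times_T\cX)^*$. Property~\eqref{pic} holds for every fibre of
$\cX$, and the {\it degree} of a curve in a fibre is its degree with respect
to $\Theta$.

\subsection{Hecke curves}
Let $E$ be any vector bundle of rank $r$ on a smooth curve $C$. We write
$\Fl(E)$ for the variety of triples $h=(y,\ell,H)$, where $y\in C$ and
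$\ell\subset H\subset E_y$ are a line and a hyperplane. It is smooth and
projective of dimension $2r-2$.

A triple $h$ defines sheaves $E^-\subset E\subset E^+$. The sections of
$E^-$ are those of $E$ with value in $H$ at $y$, and the sections of $E^+$
are those of $E(y)$ with polar part in $\ell$. Since $\ell\subset H$, the
quotient $V=E^+/E^-$ is a two-dimensional vector space supported at $y$.
Each line $s\in\PP(V)$ gives a bundle $E^-\subset E_s\subset E^+$ with the
same determinant as $E$, and $E$ itself corresponds to $o=E/E^-$. These
bundles form the {\it Hecke family}
\begin{equation}\label{hecke}
\cH=\ker\big(E^+\longrightarrow \cO_{\{y\}\times\PP(V)}(1)\big)
\end{equation}
on $C\times\PP(V)$, where $\cO(1)$ is the tautological quotient of $V$. We
call $y$ its {\it label}. We shall use three properties of this
construction.

\smallskip
(H1) For $y'\ne y$, the restriction of $\cH$ to $\{y'\}\times\PP(V)$ is
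canonically $E_{y'}\otimes\cO$. The restriction to $\{y\}\times\PP(V)$ is
$\cO(1)\oplus\cO^{r-2}\oplus\cO(-1)$, and its Harder--Narasimhan filtration
induces $\ell\subset H$ at $o$. So the pointed family determines $h$.

(H2) The family $\cH$ is a Hecke family, with label $y$, of each of its
members. If $h'$ is a triple at $y'\neq y$, then (H1) transports $h'$ to
every $E_s$. Modifying at both points gives bundles $E_{s,s'}$, which form a
Hecke family with label $y$ when $s'$ is fixed, and with label $y'$ when $s$
is fixed.

(H3) As $h$ ranges over a dense subset of $\Fl(E)$, the Kodaira--Spencer
classes of the Hecke families at $o$ span $H^1(C,\ad E)$, where $\ad E$ is
the bundle of trace-free endomorphisms. Indeed, the class attached to $h$ is
represented by the principal part $N/z$, where $z$ is a coordinate at $y$
and $N\in\mathfrak{sl}(E_y)$ has image $\ell$ and kernel $H$. Its Serre
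pairing with $\varphi\in H^0(C,\ad E\otimes K_C)$ is $\tr(N\varphi(y))$, up
to a non-zero factor. The nilpotent matrices of rank one span
$\mathfrak{sl}_r$, so only $\varphi=0$ annihilates all these classes.

\smallskip
Now let $\deg E=d$, and put $\delta(F)=d\rk F-r\deg F$ for a subsheaf
$F\subset E$. Following~\cite{NR2}, $E$ is {\it $(1,1)$-stable} if
$\delta(F)>r$ whenever $0<\rk F<r$. This is an open condition. The next
lemma is known, and we recall the argument.

\begin{lemma}{\rm \cite{NR2,Su}}\label{minimal}
A general $E\in M_C$ is $(1,1)$-stable. For such $E$, every Hecke family
consists of stable bundles and defines a rational curve of degree $r$ in
$M_C$. Every rational curve through $E$ has degree at least $r$.
\end{lemma}

\begin{proof}
A general $E$ satisfies $\delta(F)\ge k(r-k)(g-1)$ for all $F$ of rank
$k$~\cite{La}. Also $\delta(F)\equiv kd\not\equiv0\pmod r$. This gives
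$\delta(F)>r$, except when $g=2$, $k\in\{1,r-1\}$ and $\delta(F)=r-1$. In
that case $d\equiv\pm1 \pmod r$, which we have excluded. If $F\subset E_s$,
then $F\cap E^-\subset E$ has degree at least $\deg F-1$. Hence
$\delta(F)>0$, and $E_s$ is stable.

Let $f\colon\PP^1\to M_C$ be non-constant, and pull back the universal
bundle to $C\times\PP^1$. Let $\cE_i$ be its Harder--Narasimhan filtration
relative to the projection to $C$. The quotients $\cG_i$ are torsion-free,
and restrict to sums of copies of $\cO(a_i)$ on the general $\PP^1$, with
$a_1>a_2>\cdots$. Sun's formula~\cite[\S2]{Su}, which follows from
Grothendieck--Riemann--Roch, reads
$$\deg f=r\sum_i c_2(\cG_i(-a_i))+\sum_i(a_i-a_{i+1})\,\delta(\cE_i).$$
Here $\delta$ is computed on a general copy of $C$, and the Chern numbers
$c_2(\cG_i(-a_i))$ are non-negative integers. If $f$ passes through a
$(1,1)$-stable bundle, every non-zero term is at least $r$. For a Hecke
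family there is one quotient, with $c_2=1$.
\end{proof}

\subsection{Minimal curves in the special fibre}
Recall that a non-constant map $f\colon\PP^1\to X_t$ is {\it free} if
$f^*TX_t$ is globally generated. Free curves deform to free curves in the
nearby fibres, and their deformations pass through general points. Every
rational curve through a very general point is free~\cite[II.3]{Ko}. By
Lemma~\ref{minimal}, free curves in all fibres of $\cX$, including $X_0$,
have degree at least $r$. A free curve of degree $r$ is therefore birational
onto its image.

Let $\overline\cK$ be the space of one-pointed stable maps of genus $0$ and
degree $r$ to the fibres of $\cX\to T$~\cite{FP}. The evaluation map
$\ev\colon\overline\cK\to\cX$ is projective.

\begin{lemma}\label{space}
There are an open set $\cX^\circ\subset\cX$ meeting $X_0$, and a connected
component $\cK$ of $\ev^{-1}(\cX^\circ)$, with the following properties.
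Every stable map in $\ev^{-1}(\cX^\circ)$ is a free map from $\PP^1$. The
morphism $\ev\colon\cK\to\cX^\circ$ is smooth and projective with connected
fibres. Over $T^*$, the Hecke construction identifies $\cK$ with the bundle
whose fibre over $E\in\cX^\circ$ is $\Fl(E)$.
\end{lemma}

\begin{proof}
Consider a stable map whose marked point goes to a very general point
$x\in X_0$. Some non-contracted component passes through $x$. It is free, so
it has degree $r$ and all other components are contracted. By stability
there are no other components.

The stable maps which are not free maps from $\PP^1$ form a closed set, and
its image under $\ev$ is closed and misses $x$. Remove this image from
$\cX$. Remove also the closure of the set of points of $\cX^*$ which are not
$(1,1)$-stable; this closure does not contain $X_0$. Let $\cX^\circ$ be what
remains. Over $\cX^\circ$ the stable maps have no automorphisms, and
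$H^1(f^*TX_t(-1))=0$. So $\ev$ is smooth there, of relative dimension
$2r-2$.

By Lemma~\ref{minimal} and (H1), the bundle of the varieties $\Fl(E)$ over
$(\cX^\circ)^*$ maps injectively to $\ev^{-1}(\cX^\circ)^*$. This is a
proper injective morphism of smooth varieties of equal dimension, hence an
isomorphism onto a component. Let $\cK$ be the closure of that component in
$\ev^{-1}(\cX^\circ)$.
\end{proof}

We write $\cK_x$ for the fibre of $\cK$ over $x$. Let $\cP\to\cK$ be the
universal $\PP^1$-bundle, $\sigma\subset\cP$ the marked section, and
$e\colon\cP\to\cX$ the universal map. Since all the curves are free, $e$ is
smooth.

\begin{lemma}\label{smooth}
The curve $C_0$ is smooth, and the label extends to a morphism
$y\colon\cK\to\cC$. The label of a curve is unchanged when its marked point
is moved to another point lying over $\cX^\circ$.
\end{lemma}

\begin{proof}
Choose a holomorphic section $x(t)$ of $\cX^\circ$ over a small disc. The
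manifolds $\cK_{x(t)}$ form a differentiably trivial family. For $t\ne0$,
the label map $\cK_{x(t)}\to C_t$ is a bundle with simply connected fibres,
so it induces an isomorphism of fundamental groups. Hence the monodromy of
$\cC^*$ around $0$ is trivial in ${\rm Out}(\pi_1(C_t))$. This monodromy is
a product of positive powers of the Dehn twists in the vanishing cycles, one
for each node of $C_0$. Such a product is non-trivial in
${\rm Out}(\pi_1(C_t))$ unless there are no nodes~\cite{AMO}. So $C_0$ is
smooth.

The fibres of $\cC\to T$ now contain no rational curves. As $\cK$ is smooth,
the rational map $y$ is a morphism~\cite[VI.1]{Ko}. Finally, moving the
marked point of $f$ gives a morphism from the connected open set
$f^{-1}(\cX^\circ)\subset\PP^1$ to $\cK$. Its composition with $y$ is
constant, because $g>0$.
\end{proof}

In particular $\xi$ extends to $\cC$, and we have a smooth projective
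relative moduli space $\cM\to T$ with $\cM^*=\cX^*$.

Let $\psi$ be the conormal bundle of $\sigma$, viewed as a line bundle on
$\cK$. Over $\cK_x$ the map $e$ contracts $\sigma$, and therefore
\begin{equation}\label{class}
e^*\Theta\equiv r(\sigma+\psi)\quad\text{on } \cP|_{\cK_x}.
\end{equation}
Let $Z\subset\cK_x$ be a subvariety of dimension $k$. By
bend-and-break~\cite[II.5]{Ko}, no complete one-parameter family of curves
in $\cK_x$ passes through a second fixed point. Thus $e$ is generically
finite on $\cP|_Z$, and
$0<(e^*\Theta)^{k+1}\cdot\cP|_Z=r^{k+1}\,\psi^k\cdot Z$. By the
Nakai--Moishezon criterion, {\it $\psi$ is ample on $\cK_x$}.

Consider $\rho=(y,\ev)\colon\cK\to\cC\times_T\cX^\circ$. It is proper and
surjective. Let $\cW$ be the open set over which it is smooth. Then $\cW$
contains $(\cC\times_T\cX^\circ)^*$. It also meets the central fibre, by
generic smoothness, since both spaces are smooth over $T$.

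\begin{lemma}\label{flags}
The bundle $\cU$ extends to a vector bundle $\cE$ on $\cW$ in such a way
that $\rho^{-1}(\cW)$ is the bundle of flags $\ell\subset H$ in $\cE$,
compatibly with the identification over $T^*$.
\end{lemma}

\begin{proof}
Extend the line bundles $\ell^{-1}$ and $E_y/H$ from $\cK^*$ to line bundles
$\cA$ and $\cB$ on $\cK$. The tangent space of $\PP(V)$ at $o$ is
${\rm Hom}(E/E^-,E^+/E)$. So on the fibres $Y$ of $\rho$ over $\cW^*$, and
hence on all fibres over $\cW$,
$$\psi\equiv\cA+\cB,\qquad -K_Y\equiv(r-1)\psi .$$
Thus all these fibres are Fano. Wi\'sniewski's theorem~\cite{Wi} states that
the nef cone is locally constant in a smooth projective family of Fano
manifolds. It follows that $\cA$ and $\cB$ are nef on every $Y$.

By Kodaira vanishing, $h^0(Y,m\cA)=\binom{m+r-1}{r-1}$ for $m\ge0$, as on
the flag variety. By the base point free theorem, $\cA$ is the pull-back of
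an ample line bundle under a contraction of $Y$. The target has dimension
$r-1$, and this line bundle has degree one and $r$ independent sections. So
the target is $\PP^{r-1}$~\cite{KO}. The same holds for $\cB$.

We obtain a morphism $Y\to\PP^{r-1}\times\PP^{r-1}$, finite because $\psi$
is ample. Intersection numbers are constant in the family, so it is
birational onto an irreducible divisor of bidegree $(1,1)$. Such a divisor
is given by a bilinear form of rank at least two. It is normal, and it is
smooth only if the form is non-degenerate. Hence $Y$ is isomorphic to it,
and the form is non-degenerate.

Put $\cE=(\rho_*\cA)^\vee$ and $\cE'=(\rho_*\cB)^\vee$ on $\cW$. These are
vector bundles whose formation commutes with base change, and $\cE=\cU$ on
$\cW^*$. We have shown that $\rho^{-1}(\cW)$ is the divisor in
$\PP(\cE)\times_\cW\PP(\cE')$ defined by a perfect pairing with values in a
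line bundle. This is the bundle of flags in $\cE$.
\end{proof}

The bundles $\cE$ and $\cU$ together are defined outside a subset of
codimension at least two in $\cC\times_T\cX$. We denote their reflexive
extension again by $\cE$. A reflexive sheaf on a smooth variety is locally
free outside codimension three~\cite{Ha}. So the non-free locus of $\cE$ has
dimension at most $n-1$, and it projects onto a proper closed subset
$$D\subset X_0 .$$
For $x\in X_0\setminus D$ we obtain a vector bundle $E^x$ on $C_0$ with
determinant $\xi|_{C_0}$. For general $x$, the variety $\cK_x$ is birational
to $\Fl(E^x)$ by Lemma~\ref{flags}. At this stage $E^x$ might be unstable,
and might not depend on $x$ at all.

\subsection{Commutation in the limit}
Let $\kappa,\kappa'\colon T\to\cK$ be sections with
$\ev\circ\kappa=\ev\circ\kappa'$, whose labels $y(t)$ and $y'(t)$ are
distinct for all $t$. Put $S=\kappa^*\cP$, let $f\colon S\to\cX$ be the
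induced map, and let $S^\circ=f^{-1}(\cX^\circ)$. For $t\neq0$, transporting
the flag $\kappa'(t)$ along the Hecke curve $\kappa(t)$ as in (H2) defines a
morphism $\gamma\colon(S^\circ)^*\to\cK$ with $\ev\circ\gamma=f$.

\begin{lemma}\label{commute}
The map $\gamma$ extends to a morphism $S^\circ\to\cK$.
\end{lemma}

\begin{proof}
Suppose not. As $\cK\to\cX^\circ$ is projective, a sequence of point
blow-ups $\hat S\to S^\circ$ resolves $\gamma$ to a morphism $\hat\gamma$.
Some exceptional curve $\Gamma\cong\PP^1$ is not contracted by $\hat\gamma$.
Its image lies in a single fibre $\cK_x$ and has label $y'(0)$.

Let $\cQ=\hat\gamma^*\cP$, with its map $u\colon\cQ\to\cX$. For $t\ne0$ we
have $\cQ_t=S_t^\circ\times\PP^1$ and $u(s,s')=E_{s,s'}$, in the notation of
(H2). The restriction $Y=\cQ|_\Gamma$ is a Hirzebruch surface with a section
$\sigma$ and fibre class $F$. By~\eqref{class} and the ampleness of $\psi$,
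$$u^*\Theta|_Y\equiv r(\sigma+mF),\qquad m=-\sigma^2\ge1 .$$
Choose a general point $z\in Y$. Then $z\notin\sigma$, no other component of
$\cQ_0$ contains $z$, the map $u|_Y$ is quasi-finite at $z$, and
$u(z)\in\cX^\circ$. We claim that there is an irreducible curve
$R\subset Y$ through $z$ on whose normalization $u$ is a curve of degree $r$
with label $y(0)$.

Take a smooth pointed curve $(T',0)$ and a map $T'\to\cQ$ which sends $0$ to
$z$ and dominates $T$. For $t'\neq0$, consider the curve $s'={\rm const}$
through the image of $t'$. By (H2), $u$ maps it to a pointed Hecke curve
with label $y(t)$. The resulting map $T'\setminus\{0\}\to\cK$ extends over
$0$, because $u(z)\in\cX^\circ$. We get a $\PP^1$-bundle $S'\to T'$ with a
morphism to $\cX$, whose restriction $f'$ to $S'_0$ is a point of
$\cK_{u(z)}$ with label $y(0)$. We also get a birational map from $S'$ to
the closure $\cR\subset\cQ\times_TT'$ of the chosen curves, compatible with
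the maps to $\cX$.

The fibre $\cR_0$ has pure dimension one and contains $z$. Let $R$ be a
component through $z$. It lies in $Y$, and $u(R)$ is a curve. A divisor over
$R$ on the normalization of $\cR$ is therefore not exceptional over $S'$, so
it is $S'_0$. Thus $f'$ factors through a dominant map $S'_0\to R$. This map
is birational, since $f'$ is birational onto its image. The claim follows.

We now have $R\cdot(\sigma+mF)=1$, so $R\equiv a\sigma+F$ with $a\ge0$, and
$0\le R\cdot\sigma=1-am$. If $a=0$, then $R$ is a fibre of $Y\to\Gamma$, and
has label $y'(0)$. Otherwise $a=m=1$. Then $u|_Y$ factors through the
contraction $Y\to\PP^2$ of $\sigma$, and $R$ becomes a line. The pencil of
lines through $z$ gives a morphism $\PP^1\to\cK_{u(z)}$, along which the
label is constant because $g>0$. This pencil contains both $R$ and the fibre
through $z$. In either case $y(0)=y'(0)$, by Lemma~\ref{smooth}, which is a
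contradiction.
\end{proof}

For $t\ne0$, property (H1) trivializes $\PP(\cE)$ along the curve
$\{y'(t)\}\times S_t$. Suppose that $(y'(0),\ev\kappa(0))\in\cW$. We deduce
that {\it this trivialization extends to a neighbourhood in $S$ of the
marked point of $S_0$}. To see this, use Lemma~\ref{flags} to choose $r+1$
sections $\kappa'$ with label $y'(t)$ whose lines $\ell$ form a projective
frame at $t=0$. By Lemma~\ref{commute}, the transported lines are regular
sections of $\PP(\cE)$ near the marked point. They form a projective frame
at that point, hence nearby. A projective frame determines a trivialization.

\subsection{The limit curves are Hecke curves}

\begin{lemma}\label{honest}
Let $\kappa\in\cK_0$ be general, and let $f\colon\PP^1\to X_0$ be the
corresponding curve, with marked point mapping to $x$. Then $f$ avoids $D$.
Up to a line bundle on $\PP^1$, the pull-back of $\cE$ to $C_0\times\PP^1$
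is the Hecke family of $E^x$ defined by the flag $\kappa$.
\end{lemma}

\begin{proof}
Let $\cK'\subset\rho^{-1}(\cW)\setminus\ev^{-1}(D)$ be an affine open set
meeting $\cK_0$. We shrink it as needed. Put $\cP'=\cP|_{\cK'}$ and
$\cN=\cC\times_T\cP'$, and let $\cY\subset\cN$ be the graph of the label.
The central fibre $\cN_0$ is irreducible, and is the divisor of $t$.

There are two pull-backs of $\cE$ to $\cN$. The first, $\cE_1$, is taken by
$e$. As $e$ is smooth, $\cE_1$ is reflexive, and its non-free locus projects
onto $e^{-1}(D)\subset\cP'$. The second, $\cE_2$, is taken by the map
$\cP'\to\cK'\to\cX$, and is locally free. The universal flag of
Lemma~\ref{flags} gives modifications $\cE_2^-\subset\cE_2\subset\cE_2^+$
along $\cY$. The quotient $\cE_2^+/\cE_2^-$ is the pull-back to
$\cY\cong\cP'$ of a rank two bundle $\cV$ on $\cK'$.

Over $T^*$ we have $\cP'=\PP(\cV)$. After shrinking $\cK'$, we may assume
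that $\cV$ and $\cP'$ are trivial, and that this isomorphism is given by a
$2\times2$ matrix of functions on $(\cK')^*$. Multiplying by a power of $t$
and shrinking again, we make the matrix regular and nowhere zero on $\cK'$.
It defines a homomorphism
$$\lambda\colon\cV\otimes\cO_{\cP'}\longrightarrow\cO_{\cP'}(1),$$
surjective over $T^*$. On each fibre of $\cP'\to\cK'$ it is given by two
linear forms, not both zero. So {\it $\lambda$ vanishes at no more than one
point of each fibre}. Define
$$\cH'=\ker\big(\cE_2^+\longrightarrow\cV\otimes\cO_\cY
\stackrel{\lambda}{\longrightarrow}\cO_\cY(1)\big).$$
The quotient $\cE_2^+/\cH'$ is torsion-free on the divisor $\cY$, so $\cH'$
is reflexive~\cite{Ha}. It is locally free except along the zero locus of
$\lambda$ in $\cY$. Along that locus the quotient is the ideal of a
codimension two complete intersection in $\cY$. It has projective dimension
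two over $\cO_\cN$, so $\cH'$ is not locally free there.

Over $T^*$ the sheaf $\cH'$ is the Hecke family~\eqref{hecke}. Hence there
are a line bundle $\cJ$ on $\cP'$ and an isomorphism
$\theta\colon\cH'\to\cE_1\otimes\cJ$ over $\cN^*$. Away from $\cY$ we have
$\cH'=\cE_2$, and $\theta$ induces the trivialization in (H1). Multiply
$\theta$ by a power of $t$ so that it is regular and non-zero at the generic
point of $\cN_0$.

Choose general points $y'\in C_0$ and $\kappa\in\cK'_0$, and extend them to
sections over $T$. They define a surface $S\subset\cN$. By the consequence
of Lemma~\ref{commute} noted above, the projectivization of $\theta|_S$ is
an isomorphism at the general point of $S_0$. Since $\theta$ is regular and
non-zero there, it is invertible there. So $\theta$ is an isomorphism in
codimension one. Both sheaves being reflexive,
\begin{equation}\label{iso}
\cH'\cong\cE_1\otimes\cJ\quad\text{on }\cN .
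\end{equation}

Comparing non-free loci, we find that $e^{-1}(D)$ is the zero locus of
$\lambda$. In particular $f^{-1}(D)$ has at most one point. Suppose that it
is non-empty for general $\kappa$. Then $e^{-1}(D)$ contains a divisor of
$\cP'_0$. As $e$ is smooth, $D$ has a component $D_1$ of codimension one in
$X_0$, and the divisor $e^*D_1$ on $\cP'_0$ is reduced. The general curve
$f$ therefore meets $D_1$ at $\deg f^*D_1$ distinct points of $\PP^1$. But
by~\eqref{pic} the class of $D_1$ is a positive multiple of $\Theta$, so this
number is at least $r\ge2$. This is a contradiction.

Hence, for general $\kappa$, the curve $f$ avoids $D$ and $\lambda$
identifies its domain with $\PP(V)$. By~\eqref{iso}, the pull-back of $\cE$
is the Hecke family up to a twist. Over $T^*$ the marked point corresponds
to $o$, and there $\theta$ is a scalar multiple of the identity. By
continuity the same is true at $t=0$.
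\end{proof}

We can now finish the proof. Let $x\in X_0$ be general, and consider the
Kodaira--Spencer map
$$T_xX_0\longrightarrow H^1(C_0,\ad E^x)$$
of the family $\{E^x\}$. By Lemma~\ref{honest}, its image contains the
classes of the Hecke families for a dense set of points of $\Fl(E^x)$. By
(H3) it is surjective. So $\{E^x\}$ is a complete family of deformations of
$E^x$ with fixed determinant.

The approximation theorem of Narasimhan--Ramanan~\cite[Proposition~2.6]{NR1}
says that every vector bundle on a curve of genus at least two has
arbitrarily small stable deformations. Twisting by line bundles, these can
be taken with fixed determinant. Therefore $E^x$ is stable for general $x$.

Near such a point $x$, the bundle $\cE$ defines a morphism to $\cM$ which
extends the identification $\cX^*=\cM^*$. This morphism is \'etale at $x$,
by the surjectivity of the Kodaira--Spencer map. So the birational map
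$\cX\dashrightarrow\cM$ is an isomorphism outside subsets of codimension at
least two on both sides. It then identifies the relative anticanonical
algebras. Both families are Fano, so it is an isomorphism (this is the
argument of Matsusaka--Mumford~\cite{MM}). Thus $X_0\cong M_{C_0}$, and
Theorem~\ref{main} is proved.

\section{Proof of Corollary~\ref{limit}}
By Theorem~\ref{main}, $X_0\cong M_{C_0}$ for a smooth curve $C_0$. By the
first part of Theorem~\ref{local}, the family is induced near $0$ by a
holomorphic map $t\mapsto b(t)$ to the Kuranishi space of $C_0$. Thus
$M_{C_t}\cong M_{C_{b(t)}}$ for small $t\ne0$, and the second part of
Theorem~\ref{local} gives $C_t\cong C_{b(t)}$. Hence $C_t$ converges to
$C_0$. If $C_t\cong C$ for all $t\ne0$, then $C_0\cong C$, because the
moduli space of curves is separated.

\section{Concluding remarks}

(1) Together with the classical case $g=r=2$, Theorem~\ref{main} answers
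Question~\ref{q} except when $g=2$, $r\ge3$ and $d\equiv\pm1\pmod r$. Our
proof does not cover these cases. A general bundle then has a subbundle with
$\delta(F)=r-1$, and Lemma~\ref{minimal} fails. Nor do we treat non-K\"ahler
limits. The ampleness of $\Theta$ on $X_0$ is needed in Lemma~\ref{space} to
prevent the Hecke curves from breaking.

(2) One might try to transpose the argument of~\cite{AT}, with
K\"ahler--Einstein metrics in place of rational curves. This would require
such metrics on the manifolds $M_C$, a long-standing problem for which we
refer to~\cite{WW}. It would also apply only to limits $X_0$ which are
themselves K\"ahler--Einstein. Rational curves have the advantage that they
exist on every Fano limit. It follows from Theorem~\ref{main} that, for
$g\ge3$, the K\"ahler--Einstein problem for the whole K\"ahler deformation
class of $M_C$ reduces to the problem for the moduli spaces themselves.

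\begin{thebibliography}{99}

\bibitem{AT} V.~Apostolov and C.~W.~T{\o}nnesen-Friedman, {\it A remark on
K\"ahler metrics of constant scalar curvature on ruled complex surfaces},
Bull. London Math. Soc. {\bf 38} (2006), 494--500.

\bibitem{AMO} M.~Asada, M.~Matsumoto and T.~Oda, {\it Local monodromy on the
fundamental groups of algebraic curves along a degenerate stable curve},
J. Pure Appl. Algebra {\bf 103} (1995), 235--283.

\bibitem{AB} M.~F.~Atiyah and R.~Bott, {\it The Yang--Mills equations over
Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A {\bf 308} (1983),
523--615.

\bibitem{Fu} A.~Fujiki, {\it Remarks on extremal K\"ahler metrics on ruled
manifolds}, Nagoya Math. J. {\bf 126} (1992), 89--101.

\bibitem{FP} W.~Fulton and R.~Pandharipande, {\it Notes on stable maps and
quantum cohomology}, Proc. Sympos. Pure Math. {\bf 62}, Part 2 (1997),
45--96.

\bibitem{Ha} R.~Hartshorne, {\it Stable reflexive sheaves}, Math. Ann.
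{\bf 254} (1980), 121--176.

\bibitem{Hw} J.-M.~Hwang, {\it Tangent vectors and Hecke curves on the
moduli space of rank 2 vector bundles over an algebraic curve}, Duke Math.
J. {\bf 101} (2000), 179--187.

\bibitem{HM1} J.-M.~Hwang and N.~Mok, {\it Rigidity of irreducible Hermitian
symmetric spaces of the compact type under K\"ahler deformation}, Invent.
Math. {\bf 131} (1998), 393--418.

\bibitem{HM2} J.-M.~Hwang and N.~Mok, {\it Prolongations of infinitesimal
linear automorphisms of projective varieties and rigidity of rational
homogeneous spaces of Picard number 1 under K\"ahler deformation}, Invent.
Math. {\bf 160} (2005), 591--645.

\bibitem{HR} J.-M.~Hwang and S.~Ramanan, {\it Hecke curves and Hitchin
discriminant}, Ann. Sci. \'Ecole Norm. Sup. {\bf 37} (2004), 801--817.

\bibitem{Is} V.~A.~Iskovskikh, {\it Fano threefolds I}, Math. USSR Izv.
{\bf 11} (1977), 485--527.

\bibitem{KO} S.~Kobayashi and T.~Ochiai, {\it Characterizations of complex
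projective spaces and hyperquadrics}, J. Math. Kyoto Univ. {\bf 13} (1973),
31--47.

\bibitem{Ko} J.~Koll\'ar, {\it Rational curves on algebraic varieties},
Springer, Berlin, 1996.

\bibitem{La} H.~Lange, {\it Zur Klassifikation von Regelmannigfaltigkeiten},
Math. Ann. {\bf 262} (1983), 447--459.

\bibitem{MM} T.~Matsusaka and D.~Mumford, {\it Two fundamental theorems on
deformations of polarized varieties}, Amer. J. Math. {\bf 86} (1964),
668--684.

\bibitem{NR1} M.~S.~Narasimhan and S.~Ramanan, {\it Deformations of the
moduli space of vector bundles over an algebraic curve}, Ann. of Math.
{\bf 101} (1975), 391--417.

\bibitem{NR2} M.~S.~Narasimhan and S.~Ramanan, {\it Geometry of Hecke cycles
I}, in: C.~P.~Ramanujam---a tribute, Springer, Berlin, 1978, 291--345.

\bibitem{Ne} P.~E.~Newstead, {\it Stable bundles of rank 2 and odd degree
over a curve of genus 2}, Topology {\bf 7} (1968), 205--215.

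\bibitem{PP} B.~Pasquier and N.~Perrin, {\it Local rigidity of quasi-regular
varieties}, Math. Z. {\bf 265} (2010), 589--600.

\bibitem{Ra} S.~Ramanan, {\it The moduli spaces of vector bundles over an
algebraic curve}, Math. Ann. {\bf 200} (1973), 69--84.

\bibitem{Su} X.~Sun, {\it Minimal rational curves on moduli spaces of stable
bundles}, Math. Ann. {\bf 331} (2005), 925--937.

\bibitem{Ty} A.~N.~Tyurin, {\it The geometry of moduli of vector bundles},
Russian Math. Surveys {\bf 29} (1974), no.~6, 57--88.

\bibitem{WW} J.~Wang and X.~Wen, {\it Stability of representation cohomology
sheaves on moduli spaces of bundles}, arXiv:2610.01481.

\bibitem{Wi} J.~A.~Wi\'sniewski, {\it Rigidity of the Mori cone for Fano
manifolds}, Bull. London Math. Soc. {\bf 41} (2009), 779--781.

\end{thebibliography}

\end{document}
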